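# Relaxation or growth of bump-like solutions of the Cahn–Hilliard equation in a metastable background

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the long-time behavior of the Cahn–Hilliard equation on $\mathbb R^d$, $d\le 3$, for all initial data that differ from a metastable constant by a function in $H^1\cap L^1$. No smallness, symmetry or energy bound is assumed. Every solution either returns to the constant, converges to a single critical nucleus, or grows, with energy at most $-ct^{d/2}$. In the first two cases the energy gap decays at the optimal rate $t^{-d/2}$. The main tool is a lower bound for the energy in terms of the dissipation that holds arbitrarily far from equilibrium. It comes from an obstacle problem and a Liouville theorem for stable solutions.

## 1 Introduction

We consider the Cahn–Hilliard equation
$$u_t=\Delta\big(G'(u)-\Delta u\big),\qquad t>0,\ x\in\mathbb R^d,\qquad G(u)=\tfrac14(1-u^2)^2,\tag{1.1}$$
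for $d\in\{1,2,3\}$ and initial data given by a localized disturbance of a constant $m$. Biesenbach, Schubert and Westdickenberg [BSW] study bumps on the line with $m=-1$. That background minimizes the energy, so a bump can only relax and finally dissolve.

Here we take a *metastable* background,
$$-1<m<-1/\sqrt3 .$$
(The range $1/\sqrt3<m<1$ follows by symmetry.) Such a state is stable under small disturbances. It is also supersaturated, so a large bump can draw mass from it. This is the setting of Cahn and Hilliard's theory of nucleation [CH]. The theory predicts that a disturbance either dissolves or grows by diffusion, and that one stationary profile, the critical nucleus, lies on the borderline.

We prove that there is no other behavior. The obstacles are that (1.1) has no comparison principle, that the energy is unbounded from below, and that the domain is not compact.

### 1.1 The energy and the critical nucleus

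Put $w=u-m$, $a=3m^2-1>0$, and
$$W(s)=G(m+s)-G(m)-G'(m)s=\tfrac a2s^2+ms^3+\tfrac14s^4 .$$
Then $W'(s)=as-p(s)$ with $p(s)=s^2(3|m|-s)$. The zeros of $W'$ are simple, and we write them as $0<s_0<s_+$. They satisfy $s_0+s_+=3|m|$ and $W(s_+)<0<W(s_0)$. We define the chemical potential, the energy and the dissipation by
$$\mu[w]=W'(w)-\Delta w,\qquad E(w)=\int\tfrac12|\nabla w|^2+W(w),\qquad D(w)=\int|\nabla\mu[w]|^2 .$$
Equation (1.1) becomes $w_t=\Delta\mu$, and $\dot E=-D$. A large ball on which $w=s_+$ has large negative energy.

We use two known facts about the stationary equation $\Delta v=W'(v)$.

**(Q)** *The nonzero solutions in $H^1(\mathbb R^d)$ are the translates of one radial function $Q$, the critical nucleus. It satisfies $0<Q<s_+$ and decays exponentially together with its derivatives. The kernel of $\mathcal L=-\Delta+W''(Q)$ is spanned by $\partial_1Q,\dots,\partial_dQ$.*

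Indeed, nonzero solutions are positive by the maximum principle. The scaling $Q(x)=3|m|\,U(3|m|x)$ gives $\Delta U=\kappa U-U^2+U^3$ with $\kappa=a/(9m^2)\in(0,2/9)$. For $d\ge2$ the statement is then [LR, Theorem 2]. For $d=1$ it is elementary, and $Q(x)\sim e^{-\sqrt a|x|}$. Pohozaev's identity gives $E(Q)=\frac1d\int|\nabla Q|^2>0$.

**(L)** *Let $v$ be a bounded entire solution with $\int|\nabla\zeta|^2+W''(v)\zeta^2\ge0$ for all $\zeta\in C_c^\infty$. Then $v\equiv0$ or $v\equiv s_+$.*

This is a case of the main theorem of Liu, Wang, Wei and Wu [LWWW]. They show that bounded stable solutions are constant in every dimension if the nonlinearity has finitely many zeros, all simple, and there is no nonconstant bounded stable solution on $\mathbb R$. Such a solution on $\mathbb R$ would be monotone, and would join two zeros of $W'$ at which $W$ has the same value. There is no such pair. Finally, the constant $s_0$ is unstable.

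### 1.2 Results

**Theorem 1.1 (Trichotomy).** *Let $d\in\{1,2,3\}$, $m\in(-1,-1/\sqrt3)$ and $w_0\in H^1\cap L^1(\mathbb R^d)$. The solution $u=m+w$ of (1.1) with $w(0)=w_0$ satisfies exactly one of the following for all large $t$.*

*(i) Extinction:*
$$\|w(t)\|_{H^1}^2+|E(w(t))|\le Ct^{-d/2}.$$

*(ii) Convergence to the critical nucleus: there is a shift $x(t)$ with*
$$\|w(t)-Q(\cdot-x(t))\|_{H^1}^2+|E(w(t))-E(Q)|\le Ct^{-d/2}.$$
*If $d\ge2$, then $x(t)$ converges as $t\to\infty$.*

*(iii) Growth:*
$$E(w(t))\le-ct^{d/2}\qquad\text{and}\qquad\big|\{x:W(w(t,x))<0\}\big|\ge ct^{d/2}.$$

*Here $C$ depends on the solution, and $c>0$ depends only on $m$ and $d$. Case (iii) occurs if and only if $E(w(t))<0$ for some $t$.*

**Corollary 1.2 (Threshold).** *The data that lead to (i) and the data that lead to (iii) form two nonempty open subsets of $H^1\cap L^1$. Every continuous path from one set to the other contains a datum that leads to (ii).*

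The key to Theorem 1.1 is a static inequality. We abbreviate $Y(v)=\int|\nabla v|^2+v^2+v^4$.

**Theorem 1.3 (Energy and dissipation far from equilibrium).** *There are $c,C>0$, depending only on $m$, such that for all $v\in H^3(\mathbb R^d)$:*

- *if $d=3$, then $cY(v)\le E(v)+CD(v)^3$;*
- *if $d=2$ and $D(v)\le c$, then $cY(v)\le E(v)$.*

**Remark 1.4 (Optimality of the relaxation rate).** Set $N=0$ in case (i) and $N=1$ in case (ii). The rate $t^{-d/2}$ cannot be improved whenever $\int w_0\neq N\int Q$. Indeed, the proof gives $|\hat w(t,k)-\hat w_0(k)|\le C|k|^2t$ for $|k|\le1$, and $|x(t)|=o(t^{1/2})$. Hence the Fourier transform of $w-NQ(\cdot-x(t))$ stays away from zero on a ball of radius comparable to $t^{-1/2}$.

**Remark 1.5 (The growth rate).** The volume $t^{d/2}$ is that of the self-similar precipitates of Zener [Ze] and Frank [F]. We prove only the lower bound on growth, and we do not describe the shape of the growing region. For $d\ge2$, growing spheres are expected to be unstable [MS].

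### 1.3 Comments on the literature

Bates and Fife [BF] analyze the critical nucleus and the dynamics near it on a bounded interval. Nucleation by noise on an interval is studied in [BGW]. In higher dimensions, stationary spikes are constructed in [WW], and the energy barrier on large tori is determined in [GW]. On the whole space, small perturbations of stable constants are known to decay; see for example [LWZ].

Relaxation of order-one disturbances was established for kinks and bumps in [OW, OSW1, BSW], and for the planar Mullins–Sekerka interface in [OSW2]. See [KS] for recent work on kinks. In all of these problems the energy is bounded below. To our knowledge, no classification for large data in a metastable background was known in any dimension.

For bistable reaction–diffusion equations, analogous threshold theorems are proved in [Zl, DM, P, MZ]. They use the comparison principle. The closest in spirit is [MZ], where solutions are sorted by the limit of their energy.

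### 1.4 Method

The proof has three parts.

1. *A state with small chemical potential has positive energy.* We minimize a perturbed energy among all functions below $w$. Where $\mu[w]$ is small, the minimizer is almost a stable solution, so by (L) it is close to $0$ or to $s_+$. Connectedness selects $0$. Negative energy must therefore be enclosed by a region in which $\mu$ is not small, and the capacity of that region is at most a multiple of $D$. The inequality can be viewed as a diffuse analogue of the Heintze–Karcher inequality.

2. *A solution of nonnegative energy splits into $N$ nuclei and relaxes algebraically.* We follow the scheme of [OW, OSW1, BSW], which combines energy–energy–dissipation (EED) estimates with a Nash-type inequality. Schonbek's Fourier splitting [Sc] replaces their duality argument, and the decomposition is the usual one from concentration compactness [L].

3. *There is at most one nucleus.* We use that equal bumps attract each other, as in [BJP, CMY] for other equations. For $d=3$, Nash's inequality gives the trajectory finite length, in the manner of Łojasiewicz and Simon [Si]. For $d=2$ this just fails, and we first subtract a linear flow. For $d=1$ we monitor the mass between the outermost nuclei.

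### 1.5 Conventions and organization

Integrals are over $\mathbb R^d$, and $\|\cdot\|_q$ is the $L^q$ norm. We write $A\lesssim B$ for $A\le CB$. In Propositions 2.1 and 2.2, Theorem 1.3 and Subsection 3.1, constants depend only on $m$ and $d$. In Lemma 2.3 they also depend on $N$. Elsewhere they may depend on the solution.

Section 2 states the basic estimates. Section 3 proves Theorem 1.1, apart from the bound $N\le1$, which is the subject of Section 4. Section 5 contains the proofs of Theorem 1.3 and of the basic estimates.

## 2 Basic estimates

### 2.1 EED estimates

For $R,\eta>0$ and $v\in H^2$, let
$$g(x)=\|\mu[v]\|_{L^2(B_R(x))}.$$
Let $\mathcal O$ be the union of the unbounded components of the open set $\{g<\eta\}$, and put $K(v)=\mathbb R^d\setminus\mathcal O$. Thus $K(v)$ consists of the places where $\mu$ is not small, together with everything that they enclose. It is bounded, since $g$ vanishes at infinity.

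**Proposition 2.1 (Negative energy is enclosed).** *There are $R,\eta,c,C>0$ such that for all $v\in H^2(\mathbb R^d)$,*
$$cY(v)\le E(v)+C|K(v)|.$$

We fix these $R$ and $\eta$. For $d=1$ we put $\eta_1=\eta/(4\sqrt R)$, so that $|\mu|\le2\eta_1$ on $B_R(x)$ implies $g(x)<\eta$. On the line, the following dynamic statement takes the place of Theorem 1.3.

**Proposition 2.2 (The line).** *Let $d=1$. There is $\delta>0$ with the following property. For every solution with $w_0\in H^1$ and all sufficiently large $t$, the conditions*
$$\int_0^tD\,ds\le\delta t^{1/2},\qquad D(t)\le\delta t^{-1/2}\tag{2.1}$$
*imply $\|\mu(t)\|_\infty\le\eta_1$, and hence $cY(w(t))\le E(w(t))$.*

Next we look near a sum of $N\ge0$ nuclei. We write
$$Q_j=Q(\cdot-x_j),\qquad\sigma=\sum_{j=1}^NQ_j,\qquad\Theta=\sum_{i\ne j}\int Q_i^2Q_j,\qquad I=\mu[\sigma]=\sum_jp(Q_j)-p(\sigma).$$
Note that $|I|\lesssim\sum_{i\neq j}Q_iQ_j$.

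**Lemma 2.3 (EED near nuclei).** *For each $N$ there is $\varepsilon>0$ such that the following holds. Let $v=\sigma+r$, where $|x_i-x_j|\ge1/\varepsilon$ for $i\ne j$, $\|r\|_{H^2}\le\varepsilon$, and $\int r\nabla Q_j=0$ for all $j$. Then*
$$\|r\|_\infty\lesssim\|\mu[v]\|_\infty+\|I\|_\infty,\tag{2.2}$$
$$E(v)-NE(Q)+c\big(\Theta+\|r\|_{H^2}^2\big)\le C\|\mu[v]\|_2^2.\tag{2.3}$$

### 2.2 General properties of the flow

**Lemma 2.4.** *For $w_0\in H^1$ there is a unique solution $w\in C([0,\infty);H^1)$, and it depends continuously on $w_0$. For $t>0$ it is smooth with values in every $H^k$, and $\|w(t+1)\|_{H^k}$ is bounded in terms of $k$ and $\|w(t)\|_{H^1}$. Moreover $\dot E=-D$, and*
$$D(t)\le2\big(E(t-1)-E(t)\big)\qquad\text{for }t\ge1.\tag{2.4}$$

**Lemma 2.5 (Nash-type inequality).** *Suppose that $w_0\in L^1$ and $\sup_t\|w(t)\|_{H^1}<\infty$. Then $\hat w$ is bounded, and whenever $D\le1$,*
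$$\|\mu\|_2^2\lesssim D^{d/(d+2)}.\tag{2.5}$$

**Lemma 2.6 (Decomposition).** *Suppose that $\sup_t\|w(t)\|_{H^1}<\infty$ and $\|\mu(t)\|_2\to0$. Then there are $N\ge0$ and, for large $t$, $C^1$ curves $x_1(t),\dots,x_N(t)$ such that $w=\sigma+r$ with*
$$\int r\nabla Q_j=0,\qquad\|r\|_{H^2}\to0,\qquad|x_i-x_j|\to\infty\ \ (i\ne j),\qquad E\to NE(Q).$$
*The velocities satisfy*
$$|\dot x_j|\lesssim\sum_i\int|\nabla^2Q_i||\nabla\mu|\lesssim D^{1/2}.\tag{2.6}$$

## 3 Proof of the trichotomy

The three cases exclude one another, because $E$ tends to $0$, $E(Q)$ and $-\infty$, respectively. We show that (iii) holds if $E$ ever becomes negative, and that (i) or (ii) holds otherwise.

### 3.1 Negative energy

Suppose that $E(t_0)<0$, so that $E<0$ for all $t\ge t_0$.

If $d=3$, Theorem 1.3 gives $D\ge c|E|^{1/3}$. Hence $\frac{d}{dt}|E|^{2/3}\ge c$.

If $d=2$, Theorem 1.3 gives $D\ge c$.

If $d=1$, Proposition 2.2 shows that (2.1) fails at every large time. Let $t$ be large. Either the first condition fails at some time in $[t/2,t]$, or the second fails on all of $[t/2,t]$. In both cases $\int_0^tD\ge\frac\delta2t^{1/2}$.

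In each dimension we obtain $E\le-ct^{d/2}$ for large $t$. The volume bound follows from $E\ge W(s_+)\,|\{W(w)<0\}|$.

### 3.2 Nonnegative energy

Suppose that $E\ge0$ for all $t$. Then $\int_0^\infty D<\infty$, and $D\to0$ by (2.4).

*Step 1: The solution is bounded in $H^1$.* For $d=2,3$ this follows from Theorem 1.3.

For $d=1$, put $A=1+E(0)/c$, with $c$ from Proposition 2.1. There are arbitrarily large times at which (2.1) holds, and at these times $\|w\|_{H^1}^2\le A$. Now consider any time at which $\|w\|_{H^1}^2\le2A$. Then $\mu$ is bounded in $H^{-1}$. If the time is late, $D$ is small, and interpolation gives $\|\mu\|_\infty\le\eta_1$. Proposition 2.1 then improves the bound to $\|w\|_{H^1}^2\le A$. By continuity, this bound holds at all late times.

*Step 2: Decay of the energy gap.* By Lemma 2.5, $\|\mu\|_2\to0$, so Lemma 2.6 applies. The gap $\mathcal E=E-NE(Q)$ decreases to zero and is therefore nonnegative. For large $t$, (2.3) and (2.5) give
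$$\mathcal E+\Theta+\|r\|_{H^2}^2\lesssim\|\mu\|_2^2\lesssim D^{d/(d+2)}.\tag{3.1}$$
Thus $\dot{\mathcal E}\le-c\,\mathcal E^{1+2/d}$. Integrating, and then using Hölder's inequality, we find
$$\mathcal E\lesssim t^{-d/2},\qquad\int_t^{2t}D^\gamma\,ds\lesssim t^{1-\gamma(d+2)/2}\quad(0<\gamma\le1).\tag{3.2}$$

*Step 3: The number of nuclei.* In Section 4 we deduce the following from (3.1) and (3.2).

**Proposition 3.1.** *We have $N\le1$. If $N=1$ and $d\ge2$, then $x_1(t)$ converges.*

*Step 4: The rate in $H^1$.* If $N=0$, then $w\to0$ uniformly. Hence $\|w\|_{H^1}^2\lesssim E$ for large $t$, and (i) holds.

Let $N=1$, and translate so that $x_1=0$ at the time considered. The operator $\mathcal L$ has finitely many negative eigenvalues, with eigenfunctions $\psi_i$. Since $r\perp\ker\mathcal L$ and $\mathcal E=\frac12\int r\mathcal Lr+O(\|r\|_{H^1}^3)$, we have
$$\|r\|_{H^1}^2\lesssim\mathcal E+\sum_i\Big(\int r\psi_i\Big)^2 .$$
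From $\mathcal Lr=\mu+O(r^2)$ we get $|\int r\psi_i|\lesssim|\int\mu\psi_i|+\|r\|_{H^1}^2$. Splitting into low and high frequencies shows that for each $\varepsilon>0$,
$$\Big|\int\mu\psi_i\Big|\le\varepsilon\|\mu\|_{H^{-1}}+C_\varepsilon D^{1/2}\le C\varepsilon\|r\|_{H^1}+C_\varepsilon D^{1/2}.$$
Taking $\varepsilon$ small and using (2.4), we conclude that
$$\|r(t)\|_{H^1}^2\lesssim\mathcal E(t)+D(t)\lesssim\mathcal E(t-1)\lesssim t^{-d/2}.$$
This is (ii). ∎

**Proof of Corollary 1.2.** Case (iii) means that $E(w(t))<0$ for some $t$. This is an open condition, and it holds for a smoothed large ball with value $s_+$.

Near the origin of $H^1$, the energy is comparable to $\|w\|_{H^1}^2$. Hence small data stay small, and must lead to (i). So (i) holds exactly when the solution enters a fixed small open ball in $H^1$, which is again an open condition. The last claim follows because an interval is connected. ∎

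## 4 Exclusion of several nuclei

We now prove Proposition 3.1. All times in this section are large. Since $|x_i-x_j|\to\infty$, it suffices for $d\ge2$ to show that $\int^\infty|\dot x_j|\,dt<\infty$.

With $n=p(w)-\sum_jp(Q_j)$ we have
$$\mu=(a-\Delta)r-n,\qquad r_t=\Delta\mu+\sum_j\dot x_j\cdot\nabla Q_j,\qquad|n|\lesssim(\sigma+|r|)|r|+\sum_{i\ne j}Q_iQ_j.\tag{4.1}$$

### 4.1 Dimension three

By (2.6) and (3.2), $\int_t^{2t}|\dot x_j|\,ds\lesssim t^{-1/4}$. This is summable over dyadic times.

### 4.2 Dimension two

Cauchy–Schwarz gives $\int Q_iQ_j\lesssim\Theta^{1/2}$. Hence (4.1) and (3.1) yield
$$\|n\|_1\lesssim\|r\|_2+\Theta^{1/2}\lesssim D^{1/4}.\tag{4.2}$$
Fix a large $t_0$, and let $\ell$ solve the linear problem
$$\ell_t=\Delta\lambda,\qquad\lambda=(a-\Delta)\ell,\qquad\ell(t_0)=r(t_0).$$
Since $\hat r(t_0)$ is bounded, for $t\ge2t_0$ and every $j\ge0$ we have
$$\|\nabla^j\ell\|_\infty\lesssim t^{-1-j/2},\qquad\|\nabla^j\ell\|_2\lesssim t^{-1/2-j/2}.\tag{4.3}$$
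We measure the energy and the dissipation relative to $\ell$:
$$\tilde\mu=\mu-\lambda,\qquad\tilde D=\|\nabla\tilde\mu\|_2^2,\qquad\tilde{\mathcal E}=\mathcal E-\int\lambda r+\frac12\int\lambda\ell .$$
Errors will be bounded by
$$b=t^{-5/2}+t^{-2}D^{1/4}+t^{-3/2}D^{1/2},$$
which by (3.2) satisfies $\int_t^{2t}b\,ds\lesssim t^{-3/2}$.

*Step 1: Differential inequality.* By (4.1), $\int\lambda_tr=\int(\mu+n)\Delta\lambda$. Using also (2.6), (4.2) and (4.3), we get
$$\frac{d}{dt}\tilde{\mathcal E}=-\tilde D-\int n\,\Delta\lambda+\sum_j\dot x_j\cdot\int Q_j\nabla\lambda\le-\tilde D+Cb.\tag{4.4}$$
Since $\tilde{\mathcal E}\to0$, it follows that $\tilde{\mathcal E}\ge-Ct^{-3/2}$.

*Step 2: EED estimate.* We expand the energy and use $\int\lambda Q_j=\int\ell\,p(Q_j)$. This gives
$$E(w-\ell)-NE(Q)=\tilde{\mathcal E}+\int n\ell+O\Big(\int(|w|+|\ell|)\ell^2\Big)=\tilde{\mathcal E}+O(tb).$$
Also $\mu[w-\ell]=\tilde\mu+p(w)-p(w-\ell)$, and the last difference is $O(t^{-1})$ in $L^2$. After a small adjustment of the centers, Lemma 2.3 applies to $w-\ell$. We obtain
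$$\tilde{\mathcal E}\le C_1\|\tilde\mu\|_2^2+Ctb.\tag{4.5}$$

*Step 3: Improved Nash-type inequality.* The function $z=r-\ell$ vanishes at time $t_0$ and solves
$$z_t=\Delta\big((a-\Delta)z-n\big)+\sum_j\dot x_j\cdot\nabla Q_j .$$
Duhamel's formula and the bound $|k|e^{-a|k|^2\tau}\lesssim\tau^{-1/2}$ give
$$|\hat z(t,k)|\lesssim|k|\int_{t_0}^t\Big((t-s)^{-1/2}D^{1/4}+D^{1/2}\Big)ds\lesssim|k|\log t .$$
In the last step we used (3.2) on dyadic intervals, and Hölder's inequality on $[t/2,t]$.

Since $\tilde\mu=(a-\Delta)z-n$, we have $|\hat{\tilde\mu}|\lesssim|k|\log t+D^{1/4}$ for $|k|\le1$. Splitting frequencies at $|k|^2=A/t$ yields, for any fixed $A$,
$$\|\tilde\mu\|_2^2\le\frac tA\tilde D+C_A\big(t^{-2}\log^2t+t^{-1}D^{1/2}\big)\le\frac tA\tilde D+C_Atb.\tag{4.6}$$

*Step 4: Conclusion.* Take $A=\frac52C_1$. Then (4.4), (4.5) and (4.6) give
$$\frac{d}{dt}\big(t^{5/4}\tilde{\mathcal E}\big)\le-\tfrac12t^{5/4}\tilde D+Ct^{5/4}b .$$
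The last term is integrable, and $t^{5/4}\tilde{\mathcal E}$ is bounded below by Step 1. Hence $\int^\infty t^{5/4}\tilde D\,dt<\infty$, and Cauchy–Schwarz gives $\int^\infty\tilde D^{1/2}dt<\infty$. By the first inequality in (2.6),
$$|\dot x_j|\lesssim\tilde D^{1/2}+\|\nabla\lambda\|_\infty ,$$
which is integrable.

### 4.3 Dimension one

Suppose that $N\ge2$, and order the centers as $x_1<\dots<x_N$. By (3.2), $D^{4/5}$ is integrable in time.

*Step 1: Size of the errors.* Since $Q\sim e^{-\sqrt a|x|}$, (3.1) gives for $i\ne j$
$$\|Q_iQ_j\|_1+\|Q_iQ_j\|_\infty\lesssim|x_i-x_j|\,e^{-\sqrt a|x_i-x_j|}\lesssim\Theta^{9/10}\lesssim D^{3/10}.$$
Also $\|\mu\|_\infty^2\le2\|\mu\|_2D^{1/2}\lesssim D^{2/3}$. By (2.2) and (4.1), it follows that $\|r\|_\infty+\|n\|_2\lesssim D^{3/10}$.

Put $f=w-\mu/a$. Then $f-\sigma=(a-\partial_x^2)^{-1}(n+\mu_{xx}/a)$. Hence
$$\|f-\sigma\|_{H^1}\lesssim D^{3/10},\qquad\int Q_jw=\|Q\|_2^2+O(D^{3/10}).\tag{4.7}$$

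*Step 2: The outer nuclei are pulled inward.* The function
$$\Xi=\tfrac12w_x^2-W(w)+\mu w-\frac{\mu^2}{2a}$$
vanishes at infinity and satisfies $\Xi_x=f\mu_x$. Let $y$ minimize $w$ on $[x_{N-1},x_N]$. For large $t$ this is an interior point and $w(y)$ is small. At $y$ we therefore have $w_x=0$ and
$$\Xi=-\tfrac a2f^2+O(|f|^3+|\mu|^3)\le-\tfrac a4f^2+CD .$$
Thus $\int_y^\infty f\mu_x\ge\frac a4f(y)^2-CD$.

By the exponential form of the tails and (4.7),
$$\|Q_N-f\mathbf 1_{(y,\infty)}\|_2\lesssim\sigma(y)+D^{3/10}\lesssim|f(y)|+D^{3/10}.$$
Young's inequality now gives the first of the following bounds, and the second follows by reflection:
$$\int Q_N\mu_x\ge-CD^{4/5},\qquad\int Q_1\mu_x\le CD^{4/5}.\tag{4.8}$$

*Step 3: The mass between the outer nuclei.* Let $\Gamma(t,x)=\int_{x-x_N}^{x-x_1}Q$. Then $\Gamma_x=Q_1-Q_N$ and $\Gamma_t=\dot x_NQ_N-\dot x_1Q_1$. By (2.6), (4.7) and (4.8),
$$\frac{d}{dt}\int\Gamma w=\int(Q_N-Q_1)\mu_x+\int\Gamma_tw\ \ge\ \|Q\|_2^2\,(\dot x_N-\dot x_1)-CD^{4/5}.$$
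On the other hand, $|\int\Gamma w|\le\|\Gamma\|_2\|w\|_2\lesssim(x_N-x_1)^{1/2}$. Integrating in time gives
$$x_N-x_1\lesssim1+(x_N-x_1)^{1/2}.$$
This contradicts $x_N-x_1\to\infty$. ∎

## 5 Auxiliary proofs

### 5.1 The estimates far from equilibrium

**Proof of Proposition 2.1.** Fix $\theta\in(0,s_+/2)$ such that $W(s)\ge\frac a4s^2$ for all $s\le\theta$. Let $\beta(s)=s^2/(1+s^2)$, so that $|\beta'|\le1$. For $\eta\le a/8$, put $W_\eta=W-\eta\beta$, and let $E_\eta$ be the energy with potential $W_\eta$.

*Step 1: Local rigidity.* We claim that $R$ and $\eta\le a/8$ can be chosen with the following property. Suppose that $h\in H^2(\mathbb R^d)$ satisfies
$$E_\eta(h-\zeta)\ge E_\eta(h)\qquad\text{for all }0\le\zeta\in C_c^\infty,\tag{5.1}$$
$$\|W_\eta'(h)-\Delta h\|_{L^2(B_R(x))}\le\eta\big(1+|B_R|^{1/2}\big).\tag{5.2}$$
Then $|h(x)|<\theta$ or $|h(x)-s_+|<\theta$.

Otherwise there are counterexamples $h_j$ with $x=0$, $R=j$ and $\eta=j^{-2}$. They satisfy $\|W'(h_j)-\Delta h_j\|_{L^2(B_j)}\to0$. Let $\chi$ be a cutoff at unit scale, and test this relation with $\chi^4h_j$. We have
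$$W'(s)s\ge\tfrac12s^4-C\qquad\text{and}\qquad|\Delta\chi^4|\,h_j^2\le\tfrac14\chi^4h_j^4+C .$$
This bounds $h_j$ in $H^1$ on every unit ball inside $B_{j-2}$, uniformly in $j$ and in the ball. Since $H^1\subset L^6$ locally, interior regularity gives uniform $H^2$ bounds on unit balls inside $B_{j-4}$.

A subsequence therefore converges, locally uniformly and in $H^1_{\rm loc}$, to a bounded entire solution $h$ of $\Delta h=W'(h)$. The inequality (5.1) involves only the support of $\zeta$, and it passes to the limit with $\eta=0$. Hence $\int|\nabla\zeta|^2+W''(h)\zeta^2\ge0$ for all $\zeta\ge0$. Replacing $\zeta$ by $|\zeta|$, the same holds for all $\zeta$. By (L), $h\equiv0$ or $h\equiv s_+$, which is a contradiction.

*Step 2: An obstacle problem.* Given $v\in H^2$, we minimize $E_\eta$ over $\{h\in H^1:h\le v\}$. For such $h$ we have
$$W_\eta(h)\ge\tfrac a8h^2-C\mathbf 1_{\{v>\theta\}},$$
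and the set $\{v>\theta\}$ has finite measure. So minimizing sequences are bounded in $H^1$, and Fatou's lemma yields a minimizer $h$. It satisfies (5.1).

The function $h$ also solves the linear obstacle problem for $1-\Delta$ with upper obstacle $v$ and right-hand side $F=h-W_\eta'(h)\in L^2$. The Lewy–Stampacchia inequality [T, Chapter 4] states that
$$\min\{F,(1-\Delta)v\}\le(1-\Delta)h\le F .$$
Thus $h\in H^2$. In particular $h$ is continuous and vanishes at infinity.

On the open set $\{h<v\}$ we have $\Delta h=W_\eta'(h)$. On $\{h=v\}$ we have $\Delta h=\Delta v$ almost everywhere. Therefore
$$|W_\eta'(h)-\Delta h|\le|\mu[v]|+\eta\qquad\text{a.e.},$$
and (5.2) holds at every $x\in\mathcal O$.

*Step 3: Conclusion.* By Step 1, $h$ maps $\mathcal O$ into the union of the disjoint intervals $(-\theta,\theta)$ and $(s_+-\theta,s_++\theta)$. Each component of $\mathcal O$ is connected and unbounded, and $h$ vanishes at infinity. So $|h|<\theta$ on $\mathcal O$, and $W_\eta(h)\ge0$ there. Since $v$ is itself admissible,
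$$E(v)-\eta\int\beta(v)=E_\eta(v)\ge E_\eta(h)\ge-C|K(v)|.$$
Finally, $W(s)+C\beta(s)\ge c(s^2+s^4)$, so $cY(v)\le E(v)+C\int\beta(v)$. Inserting the previous bound on $\int\beta(v)$ proves the proposition. ∎

**Proof of Theorem 1.3.** Write $K=K(v)$. We have $|\nabla g(x)|\le\|\nabla\mu\|_{L^2(B_R(x))}$. Hence $g$ is Lipschitz and $\|\nabla g\|_2^2\lesssim D$. Put $\tilde g=g$ on $\mathcal O$ and $\tilde g=\eta$ on $K$. Since $g=\eta$ on $\partial\mathcal O$, we have $\tilde g\in H^1$ and $\|\nabla\tilde g\|_2^2\lesssim D$.

For $d=3$, Sobolev's inequality gives
$$\eta^6|K|\le\|\tilde g\|_6^6\lesssim D^3 .$$
Proposition 2.1 completes the proof in this case.

For $d=2$, Ladyzhenskaya's inequality gives
$$\eta^4|K|\le\|\tilde g\|_4^4\lesssim D\Big(|K|+\int\min\{g,1\}^2\Big).\tag{5.3}$$
The average of $\mu=W'(v)-\Delta v$ against a smooth bump in $B_R(x)$ is at most $C\int_{B_R(x)}|v|+|v|^3$ in absolute value. Poincaré's and Hölder's inequalities then yield
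$$\min\{g(x),1\}^2\lesssim\int_{B_R(x)}v^2+v^4+|\nabla\mu|^2.\tag{5.4}$$
Let $D$ be small. Integrating (5.4) and inserting the result into (5.3), we get $|K|\lesssim D(Y+D)$. If $K\ne\emptyset$, then $g\ge\eta$ at some point, and (5.4) forces $Y\ge c\ge D$. So $|K|\lesssim DY$ in every case. For small $D$, this term can be absorbed in Proposition 2.1. ∎

**Proof of Proposition 2.2.** Let $L=t^{1/2}$, $\delta\le1$ and $e=\frac12w_x^2+W(w)$. We take $t$ so large that $L\ge1$ and $\int|e(0)|\le\delta L$.

*Step 1: Local energy.* Define the finite quantity
$$X=1+\sup_{s\le t}\,\sup_y\frac1L\int_y^{y+L}\big(w_x^2+w^4\big)(s)\,dx .$$
The average of $\mu$ against a bump of width $L$ is $O(X^{3/4})$. The oscillation of $\mu$ over a length $L$ is at most $(LD)^{1/2}$. Evaluating $\mu=W'(w)-w_{xx}$ at the extrema of $w$ gives $\|w\|_\infty^3\lesssim1+\|\mu\|_\infty$. Together these facts yield, for $0<s\le t$,
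$$\|\mu\|_\infty+\|w\|_{C^2}\lesssim X^{3/4}+(LD)^{1/2}.\tag{5.5}$$

Let $0\le\omega\le1$ be a weight such that $\omega_x$ is supported in an interval of length $3L$ and $|\omega^{(j)}|\lesssim L^{-j}$ for $j=1,2$. Integration by parts gives
$$\frac{d}{ds}\int\omega e=-\int\omega\mu_x^2+\int\mu_x\big(\omega_x(w_{xx}-\mu)+\omega_{xx}w_x\big).$$
By (5.5), the right-hand side is $O(D+L^{-1/2}D^{1/2}X^{3/4})$. Using (2.1), we obtain for all $s\le t$
$$\Big|\int\omega e(s)\Big|\lesssim\delta^{1/2}LX^{3/4}.\tag{5.6}$$
Now $e\ge\frac18(w_x^2+w^4)-C$. Choosing bumps for $\omega$ gives $X\lesssim1+X^{3/4}$, and so $X\lesssim1$.

*Step 2: The last point where $\mu$ is not small.* We work at time $t$. There $\|w\|_{C^2}\lesssim1$, and $\mu$ oscillates by at most $\delta^{1/2}$ over a length $L$. Suppose that $\|\mu\|_\infty>\eta_1$, and let $z$ be the largest point with $|\mu(z)|=\eta_1$. If $\delta^{1/2}\le\eta_1/2$, then
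$$|\mu|\le2\eta_1\ \text{ on }[z-L,\infty),\qquad|\mu|\ge\eta_1/2\ \text{ on }[z,z+L].$$

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $y\in[z-L,z]$, the function $v=\chi(\cdot-y)w$ has $K(v)\subset[y-R,y+1+R]$. Proposition 2.1 therefore gives
$$\int_y^\infty e\ge c\int_z^\infty w^2-C .$$
Let $\omega$ increase from $0$ to $1$ across $[z-L,z]$. We average this inequality against $\omega_x(y)\,dy$ and use (5.6). The result is
$$\int_z^\infty w^2\lesssim\delta^{1/2}L+1 .$$
On the other hand, testing $\mu$ with a bump in $[z,z+L]$ gives $L\lesssim1+\int_z^{z+L}|w|$. For large $L$ this implies $\int_z^\infty w^2\gtrsim L$. If $\delta$ is small and $t$ is large, the two bounds contradict each other. ∎

### 5.2 The estimates near nuclei

**Proof of Lemma 2.3.** Put $\mathcal L_\sigma=a-\Delta-p'(\sigma)$. For small $\varepsilon$ and $r\perp\nabla Q_j$ we claim that
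$$\|r\|_{H^2}\lesssim\|\mathcal L_\sigma r\|_2,\qquad\|r\|_\infty\lesssim\|\mathcal L_\sigma r\|_\infty .$$
Otherwise, take a normalized sequence with $\mathcal L_\sigma r\to0$ and with diverging distances between the centers. Around each $x_j$, a subsequence converges locally uniformly to a bounded solution of $\mathcal L\phi=0$. This solution decays exponentially, since $\phi=(a-\Delta)^{-1}(p'(Q)\phi)$. It is orthogonal to $\nabla Q$, so it vanishes by (Q). Hence $p'(\sigma)r\to0$, and $r=(a-\Delta)^{-1}(\mathcal L_\sigma r+p'(\sigma)r)\to0$ in the relevant norm. This contradicts the normalization.

Since $\mu[v]=\mathcal L_\sigma r+I+O(r^2)$, we obtain (2.2) and $\|r\|_{H^2}\lesssim\|\mu[v]\|_2+\|I\|_2$. Taylor expansion around $\sigma$ then gives
$$E(v)+\|r\|_{H^2}^2\le E(\sigma)+C\big(\|\mu[v]\|_2^2+\|I\|_2^2\big).\tag{5.7}$$

To compute $E(\sigma)$, let $S=\sum_{i\ne j}\int p(Q_i)Q_j$ and $J=\sum_{i\ne j}\int Q_i^2Q_j^2$. Since $(a-\Delta)Q_i=p(Q_i)$, the cross terms in the quadratic part of $E(\sigma)$ sum to $S/2$. The terms $Q_i^2Q_j$ and $Q_i^3Q_j$ sum to $-S$. The remaining quartic cross terms are $O(J)$. Thus
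$$E(\sigma)-NE(Q)=-\tfrac12S+6m\sum_{i<j<k}\int Q_iQ_jQ_k+O(J).$$
The triple sum has the good sign, because $m<0$. From $Q<s_+$ we get $p(Q)\ge s_0Q^2$, and so $S\ge s_0\Theta$. Finally,
$$Q_i^2Q_j^2\le\min\{Q_i,Q_j\}\,(Q_i^2Q_j+Q_iQ_j^2),$$
so that $\|I\|_2^2\lesssim J=o(\Theta)$ as $\varepsilon\to0$. Inserting these facts into (5.7) gives (2.3). ∎

### 5.3 Proofs from Subsection 2.2

**Proof of Lemma 2.4.** The map $v\mapsto W'(v)$ is locally Lipschitz from $H^1$ to $L^2$. For $t\le1$, the operator $\Delta e^{-t\Delta^2}:L^2\to H^1$ has norm $O(t^{-3/4})$. Local existence, uniqueness, continuous dependence and smoothing follow from Duhamel's formula in the standard way. Since $W''\ge-1$,
$$\frac{d}{dt}\|w\|_2^2\le-2\|\Delta w\|_2^2+2\|\nabla w\|_2^2\le\tfrac12\|w\|_2^2 .$$
Together with $\dot E=-D$ and $E\ge\frac12\|\nabla w\|_2^2-C\|w\|_2^2$, this bounds the $H^1$ norm on finite time intervals.

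Similarly, $h=w_t=\Delta\mu$ satisfies $\|h\|_2^2\le\|\nabla h\|_2D^{1/2}$. Hence
$$\dot D=-2\int|\nabla h|^2+W''(w)h^2\le\tfrac12D .$$
This gives $D(t)\le e^{1/2}\int_{t-1}^tD$, which implies (2.4). ∎

**Proof of Lemma 2.5.** The $H^1$ bound gives $\|p(w)\|_1\lesssim1$. From
$$\hat w_t=-|k|^2(a+|k|^2)\hat w+|k|^2\widehat{p(w)}$$
we obtain $|\hat w|\lesssim\|w_0\|_1+1$. Hence $\hat\mu=(a+|k|^2)\hat w-\widehat{p(w)}$ is bounded for $|k|\le1$. For $\rho\le1$ it follows that $\|\mu\|_2^2\lesssim\rho^d+\rho^{-2}D$. We choose $\rho=D^{1/(d+2)}$. ∎

**Proof of Lemma 2.6.** Take any sequence of times tending to infinity. By Lemma 2.4, $w$ is bounded in every $H^k$ along it. By (Q), every local limit of translates of $w$ is either zero or a translate of $Q$.

We extract the nonzero limits one at a time, passing to subsequences. Their centers diverge from one another, and each accounts for $\|Q\|_2^2$ of $\|w\|_2^2$. The process therefore stops after some number $N$ of steps, and the remainder $r=w-\sigma$ tends to zero uniformly. Moreover
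$$(a-\Delta)r=\mu+p(\sigma+r)-p(\sigma)-I\to0\qquad\text{in }L^2 .$$
So $r\to0$ in $H^2$, and $E\to NE(Q)$. Since $E$ is monotone and $E(Q)>0$, the number $N$ does not depend on the sequence.

Thus $w(t)$ approaches the set of well-separated sums of $N$ nuclei. The implicit function theorem provides $C^1$ centers with $\int r\nabla Q_j=0$. Differentiating this relation gives
$$\sum_i\int(\dot x_i\cdot\nabla Q_i)\nabla Q_j-\int r\,\nabla^2Q_j\,\dot x_j=\int\nabla^2Q_j\nabla\mu .$$
The matrix of this linear system for the velocities converges to a positive multiple of the identity. This proves (2.6). ∎
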